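# On the Undecidability of Sublinear-Time Subgraph Counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Edges, stars, cliques and odd cycles can be approximately counted with an essentially optimal number of queries to the input graph, and in each case the optimal bound is a simple formula. For an arbitrary motif $H$ with $t$ copies in a graph with $m$ edges, roughly $m^{\rho}/t$ queries suffice, where $\rho$ is the fractional edge cover number of $H$. This bound is not always tight, which raises the problem of finding the optimal bound for every motif.

We prove that this problem has no effective solution. Given a connected graph $H$ and a rational number $\theta$, it is undecidable whether the copies of $H$ can be approximately counted with $m^{1-\Omega(1)}$ queries under the promise $t\ge m^{\theta}$. The same holds for running time, and in the models both with and without uniform edge samples.

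The result follows from tight bounds for a new family of motifs. From any integer linear form in the joint entropies of random variables we construct a motif whose query complexity is $\min\{m,(m^{\rho}/t)^{\beta}\}$, up to subpolynomial factors. Here $\beta=1-1/(c-\mu)$, where $c$ is an explicit integer and $\mu$ is the minimum of the form over normalized almost entropic functions. Optimal subgraph counting therefore depends on the entire almost entropic cone, including all non-Shannon information inequalities.

## 1 Introduction

Estimating how often a small graph $H$, called a motif, occurs in a large graph $G$ is one of the basic tasks of network analysis. When the occurrences are numerous, it can be done without reading most of $G$. In the *standard model*, an algorithm may ask for the degree of a vertex, for the $i$-th neighbor of a vertex, and whether two given vertices are adjacent. In the *augmented model*, it may also draw a uniformly random edge.

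Suppose that $G$ has $n$ vertices, $m$ edges and $t$ copies of $H$. Following work on edges [Fei06, GR08], stars [GRS11] and triangles [ELRS15], Eden, Ron and Seshadhri [ERS18] settled the case of $k$-cliques. Up to lower-order factors, their query complexity in the standard model is $n/t^{1/k}+\min\{m,m^{k/2}/t\}$. Assadi, Kapralov and Khanna [AKK19] then showed that about $m^{\rho(H)}/t$ queries suffice for every motif in the augmented model, where $\rho(H)$ is the fractional edge cover number. That bound is tight for cliques and odd cycles. It is not tight for the star with $p\ge 2$ leaves, for which about $m/t^{1/p}$ queries are enough [ABG+18].

The natural goal of this line of work is to obtain, for every motif, what [ERS18] obtains for cliques. The known cases suggest that the answer should be the value of some linear program associated with $H$. We show that no such description exists. One cannot even decide whether a sublinear algorithm is possible.

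### 1.1 Results

Edges are counted as ordered pairs, so $m$ is the sum of the degrees. An *embedding* of $H$ in $G$ is an injective homomorphism, and $\#H$ denotes the number of embeddings. This is the number of copies multiplied by the constant $|\mathrm{Aut}(H)|$. Algorithms are given $n$ and $m$, and hidden constants may depend on $H$.

For a real number $\theta$, let $\mathrm{Count}(H,\theta)$ be the problem of estimating $\#H$ within a factor of $2$, with probability at least $2/3$, under the promise $\#H\ge m^{\theta}$. Let $q_H(\theta)$ be the infimum of all $q$ for which this problem can be solved with $O(m^{q})$ expected queries in the augmented model. For connected $H$ with at least one edge we have $q_H(\theta)\le1$, because all edges are seen after $O(m\log m)$ samples in expectation.

**Theorem 1.** *There is no algorithm that, given a connected graph $H$ and a rational number $\theta$, decides whether $q_H(\theta)<1$. This remains true under the promise that one of the following holds.*

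1. *There is a $\delta>0$ such that, whenever $\#H\ge m^\theta$, a $(1\pm\epsilon)$-estimate of $\#H$ can be computed in expected time $O(m^{1-\delta}/\epsilon^2)$ in the augmented model, and $O(n+m^{1-\delta}/\epsilon^2)$ in the standard model.*
2. *For no $\delta>0$ can $\mathrm{Count}(H,\theta)$ be solved with $O(m^{1-\delta})$ queries, even in the augmented model and on graphs with $n=O(\sqrt m)$.*

The first-order theory of the reals is decidable. Hence no procedure can turn $H$ into a linear program, a semidefinite program, or any finite combination of these, whose value is the optimal exponent. Allowing the bound to depend on $n$ does not help. Also, every sound and computably axiomatized theory leaves the statement $q_H(\theta)<1$ undecided for some specific pair $(H,\theta)$, since otherwise we could decide it by searching for proofs.

We derive Theorem 1 from an exact determination of $q_H$ for a family of motifs. The *entropy function* of finitely valued random variables $\xi_1,\dots,\xi_r$ maps each $I\subseteq[r]$ to the joint entropy of $(\xi_i)_{i\in I}$. Limits of entropy functions are called *almost entropic*, and they form a closed convex cone $\overline\Gamma_r$. For a linear form $\Phi(h)=\sum_{\emptyset\ne I\subseteq[r]}a_Ih(I)$ with integer coefficients, let
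$$\mu(\Phi)=\min\{\Phi(h): h\in\overline\Gamma_r,\ \|h\|=1\},\qquad\text{where }\ \|h\|=\sum_{I\subseteq[r]}h(I).$$
The minimum is attained, by compactness.

**Theorem 2.** *Given $\Phi$, one can compute a connected graph $H$ and an integer $c\ge\mu(\Phi)+10$ with the following properties. Let $\rho=\rho(H)$ and*
$$\beta=1-\frac1{c-\mu(\Phi)}.$$
*Then for every $\Delta>0$,*
$$q_H(\rho-\Delta)=\min\{1,\beta\Delta\}.$$
*Moreover, whenever $\#H\ge m^{\rho-2}$, an explicit algorithm computes a $(1\pm\epsilon)$-estimate of $\#H$ in expected time $O\big((m^\rho/\#H)^{\beta}/\epsilon^2\big)$ in the augmented model.*

In particular, $\Phi\ge0$ is a valid information inequality if and only if $\beta\le1-1/c$. Thus every linear information inequality, for instance the non-Shannon inequality of Zhang and Yeung [ZY98], is equivalent to an upper bound for counting a particular motif. The algorithm in Theorem 2 is simple and does not use the value of $\mu(\Phi)$. For these motifs we know an optimal algorithm, and what we cannot determine is how fast it is.

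Our motifs are large, so the theorems leave open the complexity of specific small motifs. We also do not address whether $q_H(\theta)$ can be approximated to arbitrary precision. By Theorem 2, that would require approximating $\mu(\Phi)$.

### 1.2 Main ideas and techniques

All our motifs have a perfect matching, whose edges we call *atoms*. A motif with $j$ atoms has at most $m^j$ embeddings. If it has $m^{j-x}$ embeddings, we call $x$ its *deficit* in $G$. Drawing a random edge for each atom produces an embedding after $m^x$ attempts in expectation.

**An algorithm whose cost is a difference of deficits.** The motif $H$ contains two disjoint copies of a smaller graph $K$. Let $\Delta$ and $\kappa$ be the deficits of $H$ and $K$. If we find the two copies of $K$ separately, and only then guess the remaining atoms, the cost drops from $m^{\Delta}$ to $m^{\Delta-\kappa}$. The algorithm is therefore slowest on graphs that have many copies of $K$ and few copies of $H$.

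**Many copies of $K$ force many copies of $H$.** The rest of $H$ is obtained by gluing together parts of $K$. Gluing random embeddings in the same pattern bounds $\Delta$ by a linear expression in the entropies of a random embedding of $K$. We choose the pattern so that this expression contains $\Phi$, and obtain $\Delta\le(c-\mu)\kappa+o(1)$ when $\kappa$ is small.

The difficulty is to make this inequality tight. A graph imposes only pairwise constraints, whereas $\Phi$ involves arbitrary sets of variables. We therefore give $K$ one atom for every set of variables, and add to $\Phi$ a penalty that forces this atom to behave like the tuple of those variables. A finite, explicit penalty leaves the minimum exactly unchanged. Moreover, it can be chosen so that every part of $K$ that we glue contains an atom determining all the others. This allows us to count the embeddings of each part exactly in the hard graphs.

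**Hiding a few edges.** A near-minimizer of $\Phi$ yields a graph in which $\Delta\approx(c-\mu)\kappa$. We attach to it a complete blow-up of $K$ from which the edges between two particular classes have been removed. A rigid subgraph of $K$ ensures that this creates no new copies of $H$. Restoring slightly more than an $m^{-(\Delta-\kappa)}$ fraction of the removed edges increases $\#H$ by a large factor, so an algorithm must find one of these edges. This matches the upper bound.

**Why cliques behave differently.** A graph can be close to containing very many $k$-cliques while containing none, for example by being $(k-1)$-partite. For our motifs, the part of the graph that makes the hidden edges valuable necessarily contains copies of $H$ already. The complexity is governed by how few such copies there can be.

### 1.3 Related work

Fichtenberger, Gao and Peng [FGP20] achieve the bound of [AKK19] for exactly uniform sampling. Eden, Levi, Ron and Rubinfeld [ELRR25] extend the upper bound of [ERS18] to all Hamiltonian motifs in the standard model. For a colored version of the problem, [AKK19] gives a matching lower bound for every motif. Our results concern ordinary uncolored motifs.

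The closest algorithmic work is that of Biswas, Eden and Rubinfeld [BER21]. They sample the odd cycles and stars of a decomposition of $H$ separately, and bound the cost in terms of the numbers of these components. We apply the same idea with the larger component $K$. Hiding edges by degree-preserving switches is a standard method [ELRS15, ER18, AKK19].

Gluing random homomorphisms to bound homomorphism counts goes back to Kopparty and Rossman [KR11]; see also [Sze14]. Abo Khamis, Kolaitis, Ngo and Suciu [AKNS21] encode information inequalities as containment problems for conjunctive queries, and our gluing pattern follows their idea. Here we need a single connected, uncolored graph, injective maps, and an exact optimum that also equals the cost of the best algorithm.

Undecidability is known for linear inequalities between graph densities [HN11]. Kupavskii and Terekhov [KT26] connect almost entropic matroids with the growth exponents of set systems. The almost entropic cone is not polyhedral [Mat07], and Yashfe [Yas25], building on [KY22], proved that membership in it is undecidable. This is the source of undecidability that we use. The validity of linear information inequalities was recently shown to be undecidable as well [Und26]. Together with Theorem 2 for $\Delta=c/(2c-2)$, that result implies that the question whether $q_H(\theta)\le 1/2$ is also undecidable. We know of no earlier undecidability result for the complexity of sublinear counting.

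## 2 Preliminaries

We write $\mathrm{Ent}$ for Shannon entropy. For a set function $f$, we write $f(v)$ for $f(\{v\})$ and $f(A\mid B)$ for $f(A\cup B)-f(B)$. Almost entropic functions vanish on $\emptyset$ and are monotone and submodular. Their restrictions to subsets of the ground set are almost entropic. Since they form a convex cone [ZY97], the base of the logarithm does not matter.

We use the following two published results.

**Fact 3** (Matúš and Csirmaz [MC16]; see also [Cha03]).

1. *For finitely valued random variables $(\xi_v)_{v\in E}$ and $\xi'$, the function $S\mapsto\mathrm{Ent}((\xi_v)_{v\in S}\mid\xi')$ is almost entropic.*
2. *If $g$ is almost entropic on $E$, then so is its tight part, $S\mapsto g(S)-\sum_{v\in S}\big(g(E)-g(E-v)\big)$.*

**Fact 4** (Yashfe [Yas25]). *No algorithm decides whether the rank function of a given finite matroid is almost entropic.*

For a set $\Omega$ of $r$-tuples and $I\subseteq[r]$, let $\Omega_I$ be its projection to the coordinates in $I$. Call $\Omega$ *regular* if it is finite and nonempty and, for all $I\subseteq J$, the fibers of the projection $\Omega_J\to\Omega_I$ have equal size. In that case every $|\Omega_I|$ divides $|\Omega|$. The next claim is the usual construction by types, as in [CY02].

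**Claim 5.** *Let $h^*\in\overline\Gamma_r$ satisfy $h^*([r])<1/2$, and let $\eta>0$. For infinitely many integers $N$ there is a regular set $\Omega$ such that $|\Omega|$ divides $N$ and $\big|\log_{N^2}|\Omega_I|-h^*(I)\big|\le\eta$ for every $I$.*

*Proof.* Choose a distribution on $r$-tuples with rational probabilities whose entropy function $h'$, in bits, is within $\eta/2$ of $h^*$ and satisfies $h'([r])<1/2$. Let $\ell$ be a multiple of all the denominators. Let $\Omega$ consist of the $r\times\ell$ arrays whose columns have exactly this empirical distribution, each viewed as the $r$-tuple of its rows.

Column permutations act transitively on every $\Omega_I$ and commute with projections, so $\Omega$ is regular. Each $|\Omega_I|$ is a multinomial coefficient, equal to $2^{\ell h'(I)-O(\log\ell)}$. Take $N=|\Omega|\cdot\lceil2^{\ell/2}/|\Omega|\rceil=\Theta(2^{\ell/2})$ and let $\ell$ grow. $\square$

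## 3 The motif

Fix $\Phi$, and write $\mu=\mu(\Phi)$ and $M=\sum_I|a_I|$. Note that $|\mu|\le M$.

### 3.1 A linear form on deficits

Let $\mathcal V$ be a set with an element $v_I$ for each $I\subseteq[r]$, including $I=\emptyset$, and one more element $v_*$. The *scope* of an element is given by $\sigma(v_I)=I$ and $\sigma(v_*)=[r]$. For $S\subseteq\mathcal V$, let $\sigma(S)=\bigcup_{v\in S}\sigma(v)$. For $I\subseteq [r]$, let $P(I)=\{v_{\{i\}}:i\in I\}$, and abbreviate $P(\sigma(v))$ to $P_v$.

**Definition 6** (Topped sets). *A set $S\subseteq\mathcal V$ is topped if some $v\in S$ satisfies $\sigma(v)=\sigma(S)$.*

Singletons and the sets $P_v\cup\{v\}$ are topped. So are $\mathcal V$ and all the sets $\mathcal V-v$, because two elements have scope $[r]$.

For a function $D:2^{\mathcal V}\to\mathbb R$ with $D(\emptyset)=0$, define
$$
\begin{aligned}
f_D(S)&=\sum_{v\in S}\big(D(\mathcal V)-D(\mathcal V-v)\big)-D(S),\\
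\Pi(D)&=\sum_{v\in\mathcal V}\Big(D(v)+2f_D(P_v\cup\{v\})-f_D(v)-f_D(P_v)\Big),\\
\Lambda(D)&=\sum_{I\neq\emptyset}a_I\,f_D(v_I)+3M\cdot\Pi(D).
\end{aligned}
$$
Expanding gives $\Lambda(D)=\sum_{S\ne\emptyset}b_SD(S)$ with computable integers $b_S$. A nonempty set that is not topped enters this expansion only as some $P_v$, through the term $-f_D(P_v)$, and there it has a nonnegative coefficient. Hence
$$b_S<0\ \Longrightarrow\ S\text{ is topped.}\tag{1}$$

The next two lemmas show that $\Lambda$ has the same normalized minimum as $\Phi$.

**Lemma 7.** *Let $g$ be almost entropic on $\mathcal V$ with $g(v)\le1$ for every $v$, and let $D(S)=|S|-g(S)$. Then $\Lambda(D)\ge\mu D(\mathcal V)$.*

*Proof.* Substitution shows that $f=f_D$ is the tight part of $g$. By Fact 3, $f$ is almost entropic. So the function $h(I)=f(P(I))$ belongs to $\overline\Gamma_r$, and $\Phi(h)\ge\mu\|h\|$.

Let $\pi_v=f(v\mid P_v)+f(P_v\mid v)$. Then $\Pi=\Pi(D)=\sum_v(D(v)+\pi_v)$, and all the numbers $D(v)$ and $\pi_v$ are nonnegative. Since $P(\sigma(S))=\bigcup_{v\in S}P_v$, monotonicity and submodularity give
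$$f(S)\le h(\sigma(S))+\sum_{v\in S}f(v\mid P_v)\qquad\text{and}\qquad h(\sigma(S))\le f(S)+\sum_{v\in S}f(P_v\mid v).$$
Therefore
$$|f(S)-h(\sigma(S))|\le\sum_{v\in S}\pi_v.\tag{2}$$

By the definitions of $f_D$ and $\mathcal V$,
$$D(\mathcal V)=\sum_vD(v)+\sum_vf(v)-f(\mathcal V)\qquad\text{and}\qquad\|h\|=\sum_vh(\sigma(v))-h([r]).$$
Comparing these by means of (2) yields $\big|D(\mathcal V)-\|h\|\big|\le2\Pi$. Applying (2) to singletons, and using $|\mu|\le M$, we get
$$\sum_Ia_If(v_I)\ \ge\ \Phi(h)-M\Pi\ \ge\ \mu\|h\|-M\Pi\ \ge\ \mu D(\mathcal V)-3M\Pi.\qquad\square$$

**Lemma 8.** *For $h:2^{[r]}\to\mathbb R_{\ge0}$ with $h(\emptyset)=0$, let $D_h(S)=\sum_{v\in S}h(\sigma(v))-h(\sigma(S))$. Then $D_h(\mathcal V)=\|h\|$ and $\Lambda(D_h)=\Phi(h)$.*

*Proof.* The first identity is immediate. Since $\sigma(\mathcal V-v)=[r]$, we have $D_h(\mathcal V)-D_h(\mathcal V-v)=h(\sigma(v))$, and so $f_{D_h}(S)=h(\sigma(S))$. Also $D_h(v)=0$ for every $v$. Thus $\Pi(D_h)=0$ and $\Lambda(D_h)=\sum_Ia_Ih(I)$. $\square$

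### 3.2 The graphs $K$ and $H$

Let $\nu=2|\mathcal V|$, $s=2\nu+7$ and $L=5s+1$. Then $L$ is even and $L\equiv1\pmod s$.

**Definition 9** (The graph $K$). *The graph $K$ consists of a frame $Z$, a clique, and edges between them.*

- *The frame has vertices $z_1,\dots,z_L$. Its edges are the pairs $z_iz_j$ with $0<|i-j|<s$, together with $z_1z_L$.*
- *The clique has vertices $w_1,\dots,w_\nu$.*
- *Each $w_j$ is adjacent to exactly two frame vertices, $z_1$ and $z_{2s+j}$.*

*The atoms of $K$ are the ordered pairs $(z_{2i-1},z_{2i})$ and $(w_{2j-1},w_{2j})$. We identify the atoms of the clique with the elements of $\mathcal V$. The total number of atoms is $k=L/2+|\mathcal V|$.*

Let $K_1$ be a copy of $K$. For $A\subseteq B\subseteq\mathcal V$, a *piece of type $(A,B)$* consists of fresh copies of the atoms in $B\setminus A$. Their vertices are joined, exactly as in $K$, to each other, to the atoms of $K_1$ in $A$, and to the frame of $K_1$. A piece with $A=B$ is empty.

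**Definition 10** (The motif $H$). *Starting from $K_1$, do the following.*

1. *For each $S$ with $b_S>0$, add $b_S$ pieces of type $(S,\mathcal V)$.*
2. *For each $S$ with $b_S<0$, add $|b_S|$ pieces of type $(\emptyset,S)$.*
3. *Add $M+8$ more pieces of type $(\emptyset,\mathcal V)$.*
4. *Add a new copy $K_2$ of $K$, and identify its atom $v_\emptyset$ with the copy of $v_\emptyset$ in the last piece.*

*Let $c=M+10+\sum_{S:\,b_S>0}b_S$.*

The graph $H$ is connected, and $K_1$ and $K_2$ are vertex-disjoint. The atoms of $H$ form a perfect matching, so $\rho=\rho(H)$ is their number:
$$\rho=2k-1+\sum_{\text{pieces}}|B\setminus A|.\tag{3}$$
We have $c-\mu\ge10$, and hence $9/10\le\beta<1$. By (1), the set $B$ of every piece is topped. Finally, for every $D$ with $D(\emptyset)=0$, the construction gives
$$\sum_{\text{pieces}}\big(D(B)-D(A)\big)=(c-2)\,D(\mathcal V)-\Lambda(D).\tag{4}$$

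## 4 The algorithm

### 4.1 The main algorithm and its procedures

> **Sample-$K$**
> 1. Draw an independent uniform ordered edge for each atom of $K$. This is one *attempt*.
> 2. Check with pair queries whether the resulting map is an embedding. If it is, return it. Otherwise go to Step 1.

> **Try-$H$**
> 1. Call Sample-$K$ twice, and use the results as the images of $K_1$ and $K_2$.
> 2. Draw an independent uniform ordered edge for each of the other $\rho-2k$ atoms of $H$.
> 3. Check with pair queries whether the resulting map is an embedding of $H$. Succeed if it is, and fail otherwise.

> **Approximate-$H$** $(\epsilon)$
> 1. Let $R=\lceil384/\epsilon^2\rceil$.
> 2. Make $R$ calls to Sample-$K$, and let $R_1$ be the total number of attempts.
> 3. Call Try-$H$ until it has succeeded $R$ times, and let $R_2$ be the number of calls.
> 4. Return $m^{\rho}\,(R/R_1)^2\,(R/R_2)$.

**Theorem 11.** *Suppose that $\#H\ge m^{\rho-2}$ and $0<\epsilon<1$. With probability at least $2/3$, Approximate-$H$ returns a value in $(1\pm\epsilon)\#H$. Its expected running time is $O\big((m^\rho/\#H)^\beta/\epsilon^2\big)$.*

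The running time rests on the following lemma, which is proved in Subsection 4.2.

**Lemma 12.** *Suppose that $\#K=m^{k-\kappa}$ with $\kappa\le1/4$, and that $m$ exceeds a constant depending on $H$. Then $\#H\ge\frac14\,m^{\rho-(c-\mu)\kappa}$.*

*Proof of Theorem 11.* Write $\#K=m^{k-\kappa}$ and $\#H=m^{\rho-\Delta}$, where $\kappa\ge 0$ and $0\le\Delta\le2$. An attempt succeeds with probability $p_1=m^{-\kappa}$, and Sample-$K$ returns a uniform embedding of $K$. So Try-$H$ produces each embedding of $H$ with probability $(\#K)^{-2}m^{-(\rho-2k)}$, and succeeds with probability $p_2=m^{2\kappa-\Delta}$. In particular, $\#H=m^\rho p_1^2p_2$.

Each $R_i$ is a sum of $R$ independent geometric variables. Its mean is $R/p_i$ and its variance is at most $R/p_i^2$. By Chebyshev's inequality, $R_i\in(1\pm\epsilon/8)R/p_i$ except with probability at most $64/(\epsilon^2R)\le1/6$. When this holds for both $i$, the output lies in $(1\pm\epsilon)\#H$.

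A call to either procedure takes expected time $O(m^\kappa)$. By Wald's identity and the fact that $p_2\le1$, the total expected time is
$$O(Rm^{\kappa}/p_2)=O(m^{\Delta-\kappa}/\epsilon^2).$$
It remains to show that $m^{\kappa}=\Omega(m^{\Delta/(c-\mu)})$, and we may assume that $m$ is large. If $\kappa>1/4$, this follows from $\Delta/(c-\mu)\le2/10$. Otherwise, Lemma 12 gives $m^\Delta\le4m^{(c-\mu)\kappa}$. $\square$

### 4.2 Proof of Lemma 12

Let $X$ be a uniformly random embedding of $K$ in $G$. For a set $S$ of atoms or vertices, let $X_S$ be the restriction of $X$ to $S$. In this proof entropies are taken to base $m$. The image of an atom is an ordered edge, so its entropy is at most $1$.

For $S\subseteq\mathcal V$, let $g(S)=\mathrm{Ent}(X_S\mid X_Z)$ and $D(S)=|S|-g(S)$. By Fact 3 and Lemma 7, $\Lambda(D)\ge\mu D(\mathcal V)$. Furthermore,
$$k-\kappa=\mathrm{Ent}(X_Z)+g(\mathcal V)\le k-D(\mathcal V),$$
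so $D(\mathcal V)\le\kappa$.

**A random homomorphism with large entropy.** Define a random map $Y$ from $H$ to $G$ in the following steps, using fresh randomness in each.

1. Map $K_1$ according to the distribution of $X$.
2. For each piece in turn, of type $(A,B)$, map it according to the conditional distribution of $X_{B\setminus A}$, given that $X_{Z\cup A}$ takes the values already chosen on $K_1$.
3. Map $K_2$ according to the conditional distribution of $X$, given that $X_{v_\emptyset}$ takes the value already chosen for the shared atom.

In every step, the new vertices together with the vertices that we condition on have the same joint distribution as under $X$. Every edge of $H$ lies within one of these vertex sets, so $Y$ is a homomorphism.

A piece contributes entropy $g(B)-g(A)=|B\setminus A|-D(B)+D(A)$. The last step contributes at least $k-\kappa-1$. By the chain rule, (3) and (4),
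$$
\begin{aligned}
\mathrm{Ent}(Y)&\ge\rho-2\kappa-(c-2)D(\mathcal V)+\Lambda(D)\\
&\ge\rho-2\kappa-(c-2-\mu)D(\mathcal V)\ \ge\ \rho-(c-\mu)\kappa.
\end{aligned}\tag{5}
$$

**The homomorphism is almost always injective.** For every vertex $u$ of $K$, the vertices of $K-u$ can be partitioned into one triangle and $k-2$ edges. This is clear when $u$ lies in the clique. When $u$ lies in the frame, list the remaining frame vertices in order, take the first three as the triangle, and pair up the others consecutively.

Let $\mathsf A$ be the adjacency matrix of $G$. The number of ordered triangles in $G$ is $\mathrm{tr}\,\mathsf A^3\le(\mathrm{tr}\,\mathsf A^2)^{3/2}=m^{3/2}$. Hence $\#(K-u)\le m^{k-1/2}$. It follows that any rule, deterministic or randomized, for guessing $X_u$ from the other values of $X$ is correct with probability at most
$$\#(K-u)/\#K\le m^{-1/4}.$$

Two vertices of $H$ that are mapped in the same step have different images. Suppose instead that $u'$ is mapped in an earlier step than $u$. Given the values conditioned on in the step of $u$, the images $Y_u$ and $Y_{u'}$ are independent. So $Y_{u'}$ is a randomized guess of the above kind, and $\Pr[Y_u=Y_{u'}]\le m^{-1/4}$. The probability $p$ that $Y$ is not injective is therefore at most $2\rho^2m^{-1/4}$.

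For large $m$ we have $p<1$, so $\#H\ge1$. There are at most $m^\rho$ homomorphisms from $H$ to $G$. Conditioning on whether $Y$ is injective gives
$$\mathrm{Ent}(Y)\le\log_m2+\log_m\#H+p\rho.$$
For large $m$ we also have $m^{p\rho}\le2$, and the lemma follows from (5). $\square$

## 5 The lower bound

**Theorem 13.** *Let $0<\Delta\le1/\beta$ and $0<\zeta<\beta\Delta/3$. For infinitely many $m$, every algorithm for $\mathrm{Count}(H,\rho-\Delta)$ in the augmented model makes $\Omega(m^{\beta\Delta-3\zeta})$ expected queries on some graph with $m$ edges and $O(\sqrt m)$ vertices that satisfies the promise.*

### 5.1 The hard graphs

Let $\theta=\rho-\Delta$ and $\kappa=\Delta/(c-\mu)$. Then $\beta\Delta=\Delta-\kappa$ and $\kappa\le1/9$. Choose $h^*\in\overline\Gamma_r$ with $\|h^*\|=\kappa$ and $\Phi(h^*)=\mu\kappa$, so that $c\|h^*\|-\Phi(h^*)=\Delta$.

Apply Claim 5 with a sufficiently small $\eta$. We obtain arbitrarily large $N$ and a regular set $\Omega$, with $|\Omega|$ dividing $N$, such that $h(I)=\log_{N^2}|\Omega_I|$ satisfies
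$$\|h\|\le\kappa+\zeta\qquad\text{and}\qquad c\|h\|-\Phi(h)\ge\Delta-\zeta.\tag{6}$$

**The template.** Take two copies $K^a$ and $K^b$ of $K$, and identify their atoms $v_\emptyset$. Add two vertices $d,d'$ and the path $z_1^a,d,d',z_L^a$. Call the resulting graph $T$. The path and the edge $z_1^az_L^a$ form a $4$-cycle, which we call the *switch*.

For $x\in\{0,1\}^{N\times N}$, the graph $G_x$ consists of a main part and a disjoint clique.

**The main part.** Replace each vertex of $T$ by a *class* of $N$ independent vertices. For each atom $v\in\mathcal V$ of $K^b$, label the class of the *first* vertex of $v$ by the elements of $\Omega_{\sigma(v)}$, using every label equally often. No other class is labeled. The label of the shared atom $v_\emptyset$ is the empty tuple, which will impose no restriction.

For each edge of $T$ outside the switch, join the two classes completely, with one exception: two labeled vertices are joined only if their labels agree on their common coordinates.

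It remains to describe the switch. Denote the classes of $z_1^a$, $z_L^a$, $d'$ and $d$ by $\{p_i\}$, $\{q_j\}$, $\{p'_i\}$ and $\{q'_j\}$, respectively. For each $(i,j)\in[N]^2$:

- if $x_{ij}=1$, add the edges $p_iq_j$ and $p'_iq'_j$;
- if $x_{ij}=0$, add the edges $p_iq'_j$ and $p'_iq_j$.

The edge determined by $x_{ij}$ occupies position $j$ in the adjacency lists of $p_i$ and $p'_i$, and position $i$ in those of $q_j$ and $q'_j$. All other list entries, and all degrees, are independent of $x$.

**The clique.** Let $\overline m=(|V(T)|+1)^2N^2$, and add a disjoint clique on $\lceil\overline m^{\,\theta/(2\rho)}\rceil+2\rho=o(N)$ vertices. It contains at least $\overline m^{\,\theta}$ and at most $O(N^{2\theta})$ embeddings of $H$.

All the graphs $G_x$ have the same number of vertices, $n=O(N)$, and the same number of edges, $m=\Theta(N^2)$. For large $N$ we have $m\le\overline m$, so they all satisfy the promise $\#H\ge m^\theta$.

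### 5.2 Counting embeddings

We first show that the frame allows $H$ to be mapped only in the intended ways.

**Claim 14.** *Let $j\in[\nu]$, and let $\varphi$ be a homomorphism from $K[Z\cup\{w_j\}]$ to $T$. Then there is $\alpha\in\{a,b\}$ such that $\varphi$ maps every vertex to its own copy in $K^\alpha$.*

*Proof.* Call the sets $W_i=\{z_i,\dots,z_{i+s-1}\}$, for $1\le i\le L-s+1$, *windows*. Vertices of $T$ outside the two frames have degree at most $2\nu+2<s-1$. The vertices $z_1$ and $z_L$ have no common neighbor in a frame, and no edge joins the two frames. So the $s$-cliques of $T$ are exactly the windows of its frames.

Thus $\varphi$ maps each window bijectively onto a window. The images of $W_i$ and $W_{i+1}$ share at least $s-1$ vertices. Hence all images lie in one frame, which we identify with $Z$, and the positions of consecutive images differ by at most $1$.

Every window contains each index residue modulo $s$ exactly once. So $\varphi(z_i)$ and $\varphi(z_{i+s})$ have the same residue, namely the one missing from $\varphi(W_i\cap W_{i+1})$. Since $L\equiv1\pmod s$, the adjacent vertices $\varphi(z_1)$ and $\varphi(z_L)$ have the same residue. They must therefore be $z_1$ and $z_L$, in some order.

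Suppose that $\varphi(z_1)=z_1$. Then $\varphi$ fixes the first and last windows as sets. Positions change by at most $1$ at each step, so it fixes every window as a set. It then fixes the singletons $W_i\setminus W_{i+1}$ and $W_{i+1}\setminus W_i$, and so it is the identity on $Z$. By symmetry, if $\varphi(z_1)=z_L$, then $\varphi$ is the reversal $z_i\mapsto z_{L+1-i}$.

Under the reversal, $\varphi(w_j)$ would be a common neighbor of $z_L$ and $z_{3s+2-j}$. The neighbors of $z_L$ are $z_1$, the vertices $z_{4s+2},\dots,z_{5s}$, and possibly $d'$. None of them is adjacent to $z_{3s+2-j}$. So $\varphi$ is the identity on $Z$. Finally, the only common neighbor of $z_1$ and $z_{2s+j}$ in $T$ is the corresponding copy of $w_j$. $\square$

A homomorphism from $H$ to the main part of $G_x$ induces a homomorphism to $T$. By Claim 14, it sends every vertex of $K_1$ and of the pieces to the class of its own copy in a single $K^\alpha$. Likewise, it sends $K_2$ to the classes of a single $K^{\alpha'}$. We call $(\alpha,\alpha')$ the *kind* of the homomorphism.

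**Lemma 15.** *The graph $G_0$, given by the all-zero matrix, satisfies $\#H=O(N^{2(\theta+\zeta)})$. If $x$ has $\tau$ ones, then $G_x$ satisfies $\#H=\Omega(\tau N^{2(\rho-1-\kappa-\zeta)})$.*

*Proof.* We first count maps into the classes of $K^b$. Its frame classes are completely joined to all neighboring classes, so they impose no restriction.

Let $A\subseteq B\subseteq\mathcal V$ with $B$ topped. Suppose that the atoms of $A$ have been mapped so that their labels are projections of one element of $\Omega$. In any extension to $B$, all labels are projections of the label of an atom with scope $\sigma(B)$. By regularity, this label can be chosen in $|\Omega_{\sigma(B)}|/|\Omega_{\sigma(A)}|$ ways. Given the labels, each atom $v\in B\setminus A$ has $N^2/|\Omega_{\sigma(v)}|$ possible images. The number of extensions is therefore exactly
$$N^{2(|B\setminus A|-D_h(B)+D_h(A))}.\tag{7}$$
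In particular, $K$ has $N^{2(k-\|h\|)}$ maps into the classes of $K^b$. For any fixed image of $v_\emptyset$, it has $N^{2(k-1-\|h\|)}$ such maps.

In $G_0$ there is no edge between the classes of $z_1^a$ and $z_L^a$, so every homomorphism to the main part has kind $(b,b)$. Map $K_1$, then the pieces, and then $K_2$. Since the set $B$ of every piece is topped, (7) applies to all of them. By (3), (4) and Lemma 8, the number of homomorphisms is $N^{2e}$, where
$$e=\rho-2\|h\|-(c-2)D_h(\mathcal V)+\Lambda(D_h)=\rho-c\|h\|+\Phi(h).$$
By (6), $e\le\theta+\zeta$. As $H$ is connected, every other embedding lies inside the clique, and there are $O(N^{2\theta})$ of these.

In $G_x$ we count only embeddings of kind $(a,b)$. Together, $K_1$ and the pieces have $2(\rho-k+1)$ vertices. The edge $z_1z_L$ of $K_1$ has $\tau$ possible images. Every other edge of $K^a$ corresponds to a complete bipartite graph, so the remaining vertices can be mapped injectively in at least $(N-2\rho)^{2(\rho-k)}$ ways.

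The rest of $K_2$ can then be mapped in $N^{2(k-1-\|h\|)}$ ways. Its vertices go to distinct classes that have not been used so far, so all these maps are injective. The total is $\Omega(\tau N^{2(\rho-1-\|h\|)})$, and (6) completes the proof. $\square$

### 5.3 Proof of Theorem 13

Let $\tau=\lceil N^{2(1-\beta\Delta+3\zeta)}\rceil$. Since $0<1-\beta\Delta+3\zeta<1$, we have $\tau\le N^2$ and $\tau\le2N^{2(1-\beta\Delta+3\zeta)}$. Let $x$ be a uniformly random matrix with exactly $\tau$ ones.

By Lemma 15 and the identity $\beta\Delta=\Delta-\kappa$, the graph $G_x$ has $\Omega(N^{2(\theta+2\zeta)})$ embeddings of $H$. This exceeds the number in $G_0$ by a factor of $\Omega(N^{2\zeta})$. For large $N$, the outputs of a correct algorithm on $G_0$ and on the random graph $G_x$ must therefore be at total variation distance at least $1/3$.

The answer to a degree, neighbor or pair query depends on at most one entry of $x$, whose position is determined by the query. An edge sample is a neighbor query at a uniformly random list position, and the set of list positions does not depend on $x$. So it, too, reads at most one entry.

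Suppose that the algorithm makes $Q$ expected queries on $G_0$. Run it on $G_0$ and on $G_x$ with the same random choices. The two runs coincide unless one of the entries read in the first run equals $1$ in $x$. The first run is independent of $x$, so this happens with probability at most $Q\tau/N^2$. Hence
$$Q\ge\frac{N^2}{3\tau}=\Omega(m^{\beta\Delta-3\zeta}).\qquad\square$$

## 6 Proofs of the main theorems

### 6.1 Proof of Theorem 2

Take $H$ and $c$ from Definition 10. The statement about running time is Theorem 11.

If $\beta\Delta\le1$, then $\Delta<2$. Theorem 11 with $\epsilon=1/2$ gives $q_H(\rho-\Delta)\le\beta\Delta$, and Theorem 13 with $\zeta\to0$ gives the reverse inequality.

Increasing $\Delta$ weakens the promise, so $q_H(\rho-\Delta)$ is nondecreasing in $\Delta$. It equals $1$ at $\Delta=1/\beta$ and never exceeds $1$. Hence it equals $1$ for all $\Delta\ge1/\beta$. $\square$

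### 6.2 Proof of Theorem 1

A matroid is *connected* if every two of its elements lie in a common circuit. The rank function of a connected matroid on at least two elements spans an extreme ray of the cone of polymatroids [Ngu78]. We need the following form of this fact.

**Claim 16.** *Given a connected matroid on $[r]$, where $r\ge2$, one can compute an integer form $\Phi$ such that $\mu(\Phi)=0$ if its rank function $\mathrm{rk}$ is almost entropic, and $\mu(\Phi)>0$ otherwise.*

*Proof.* Let
$$\Phi(h)=\sum_{I\text{ independent}}\Big(\sum_{i\in I}h(i)-h(I)\Big)+\sum_{C\text{ circuit}}\ \sum_{i\in C}\big(h(C)-h(C-i)\big).$$
Every summand is nonnegative on $\overline\Gamma_r$ and vanishes at $\mathrm{rk}$, which is not the zero function. So $\mu(\Phi)\ge0$, with equality if $\mathrm{rk}\in\overline\Gamma_r$.

Conversely, suppose that $\Phi(h)=0$ for some $h\in\overline\Gamma_r$ with $\|h\|=1$. Then every summand vanishes. For a circuit $C$ and any $i\in C$, this gives $h(C)=\sum_{j\in C-i}h(j)$. So $h$ takes the same value on all elements of $C$. By connectivity, it takes a single value $\lambda$ on all elements of $[r]$.

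Let $B$ be a maximal independent subset of a set $I$. Each $i\in I\setminus B$ lies in a circuit $C\subseteq B\cup\{i\}$, and so $h(i\mid B)\le h(i\mid C-i)=0$. Therefore $h(I)=h(B)=\lambda\,\mathrm{rk}(I)$. Since $h\ne0$, we have $\lambda>0$, and $\mathrm{rk}=h/\lambda$ is almost entropic. $\square$

Given a connected matroid on at least two elements, compute $\Phi$ by Claim 16, and then $H$ and $c$ by Definition 10. Let
$$\Delta=\frac c{c-1}\qquad\text{and}\qquad\theta=\rho-\Delta.$$

If the rank function is almost entropic, then $\mu=0$ and $\beta\Delta=1$. By Theorem 13, the second alternative of Theorem 1 holds.

If it is not almost entropic, then $\mu>0$, so $\beta<1-1/c$ and $\delta=1-\beta\Delta$ is positive. Theorem 11 gives expected time $O(m^{1-\delta}/\epsilon^2)$ in the augmented model. In the standard model, we first query all degrees and build an alias table [Wal77] in time $O(n)$. A uniform edge can then be drawn in constant time, by choosing a vertex with probability proportional to its degree and querying a random neighbor. So the first alternative holds.

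A procedure that distinguishes the two alternatives would thus decide whether a connected matroid on at least two elements is almost entropic. Every matroid is the direct sum of its connected components, and these can be computed. Almost entropic functions are closed under restrictions and direct sums, and one-element matroids are almost entropic. Hence a matroid is almost entropic exactly when all its components with at least two elements are. The procedure would therefore decide the question for all matroids, contradicting Fact 4. $\square$

## References

[ABG+18] M. Aliakbarpour, A. S. Biswas, T. Gouleakis, J. Peebles, R. Rubinfeld, and A. Yodpinyanee. Sublinear-time algorithms for counting star subgraphs via edge sampling. *Algorithmica*, 80(2):668–697, 2018.

[AKK19] S. Assadi, M. Kapralov, and S. Khanna. A simple sublinear-time algorithm for counting arbitrary subgraphs via edge sampling. In *ITCS*, 2019. arXiv:1811.07780.

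[AKNS21] M. Abo Khamis, P. G. Kolaitis, H. Q. Ngo, and D. Suciu. Bag query containment and information theory. *ACM Transactions on Database Systems*, 2021. arXiv:1906.09727.

[BER21] A. S. Biswas, T. Eden, and R. Rubinfeld. Towards a decomposition-optimal algorithm for counting and sampling arbitrary motifs in sublinear time. In *RANDOM*, 2021. arXiv:2107.06582.

[Cha03] T. H. Chan. Balanced information inequalities. *IEEE Transactions on Information Theory*, 2003.

[CY02] T. H. Chan and R. W. Yeung. On a relation between information inequalities and group theory. *IEEE Transactions on Information Theory*, 2002.

[ELRR25] T. Eden, R. Levi, D. Ron, and R. Rubinfeld. Approximately counting and sampling Hamiltonian motifs in sublinear time. In *STOC*, 2025. arXiv:2503.09810.

[ELRS15] T. Eden, A. Levi, D. Ron, and C. Seshadhri. Approximately counting triangles in sublinear time. In *FOCS*, 2015.

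[ER18] T. Eden and W. Rosenbaum. Lower bounds for approximating graph parameters via communication complexity. In *APPROX/RANDOM*, 2018. arXiv:1709.04262.

[ERS18] T. Eden, D. Ron, and C. Seshadhri. On approximating the number of $k$-cliques in sublinear time. In *STOC*, 2018. arXiv:1707.04858.

[Fei06] U. Feige. On sums of independent random variables with unbounded variance and estimating the average degree in a graph. *SIAM Journal on Computing*, 35(4):964–984, 2006.

[FGP20] H. Fichtenberger, M. Gao, and P. Peng. Sampling arbitrary subgraphs exactly uniformly in sublinear time. In *ICALP*, 2020. arXiv:2005.01861.

[GR08] O. Goldreich and D. Ron. Approximating average parameters of graphs. *Random Structures and Algorithms*, 32(4):473–493, 2008.

[GRS11] M. Gonen, D. Ron, and Y. Shavitt. Counting stars and other small subgraphs in sublinear-time. *SIAM Journal on Discrete Mathematics*, 25(3):1365–1411, 2011.

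[HN11] H. Hatami and S. Norine. Undecidability of linear inequalities in graph homomorphism densities. *Journal of the American Mathematical Society*, 2011.

[KR11] S. Kopparty and B. Rossman. The homomorphism domination exponent. *European Journal of Combinatorics*, 2011.

[KT26] A. Kupavskii and N. Terekhov. Almost entropic matroids and $(k,L)$-systems. arXiv:2610.27892, 2026.

[KY22] L. Kühne and G. Yashfe. On entropic and almost multilinear representability of matroids. Preprint, 2022; *Duke Mathematical Journal*.

[Mat07] F. Matúš. Infinitely many information inequalities. In *ISIT*, 2007.

[MC16] F. Matúš and L. Csirmaz. Entropy region and convolution. *IEEE Transactions on Information Theory*, 2016. Fact 3 is Lemma 1 and Theorem 1 of arXiv:1310.5957.

[Ngu78] H. Q. Nguyen. Semimodular functions and combinatorial geometries. *Transactions of the American Mathematical Society*, 1978.

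[Sze14] B. Szegedy. An information theoretic approach to Sidorenko's conjecture. Preprint, 2014.

[Und26] Undecidability of bag query containment and unconditional linear information inequalities. arXiv:2612.24918, 2026.

[Wal77] A. J. Walker. An efficient method for generating discrete random variables with general distributions. *ACM Transactions on Mathematical Software*, 3(3):253–256, 1977.

[Yas25] G. Yashfe. On the recognition problem for limits of entropy functions. arXiv:2509.06302, 2025.

[ZY97] Z. Zhang and R. W. Yeung. A non-Shannon-type conditional inequality of information quantities. *IEEE Transactions on Information Theory*, 1997.

[ZY98] Z. Zhang and R. W. Yeung. On characterization of entropy function via information inequalities. *IEEE Transactions on Information Theory*, 1998.
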